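\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\bet}{\boldsymbol{\beta}}
\newcommand{\om}{\boldsymbol{\omega}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vm}{\mathbf{m}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vF}{\mathbf{F}}
\begin{document}
\title{Weyl's inequality and systems containing forms of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Given integer forms $F_1,\ldots,F_r$ of degree $d\ge2$, let $b_j$ be the
largest number such that every $j$-dimensional subspace of their rational
pencil contains at least one form whose singular locus has codimension
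$b_j$ or more. We prove the Hardy-Littlewood asymptotic formula for the
system $F_1=\ldots=F_r=0$ under the hypothesis
\[
  \frac1{b_1}+\ldots+\frac1{b_r}<\frac1{(d-1)2^{d+2}}.
\]
The theorems of Birch and his successors need every form in the pencil to
have rank at least of order $r$. Here it is enough that
$b_j\gg_d j(1+\log j)^2$, a condition in which $r$ does not occur, whereas
$b_j\ge j$ is already necessary for a complete intersection.\\
We also show that Birch's theorem on forms of odd degree does not in
general admit a linear bound: there is a field to which it applies, but
over which the number of variables needed to solve $r$ cubic equations
grows faster than any multiple of $r$.
\end{abstract}
\maketitle

\section{Introduction}
\label{intro}
Consider forms $F_1,\ldots,F_r\in\Z[X_1,\ldots,X_s]$ of a common degree
$d\ge2$. For $\va\in\C^r$ write $\va\cdot\vF=a_1F_1+\ldots+a_rF_r$, and put
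\[
  V_\va^*=\{\vx\in\C^s:\nabla(\va\cdot\vF)(\vx)=\mathbf0\},\qquad
  b(\va)=s-\dim V_\va^*.
\]
We call $b(\va)$ the \textit{rank} of $\va\cdot\vF$; for $d=2$ it is the
usual rank. By a box we mean a product of intervals contained in
$[-1,1]^s$. Let $\varrho(P)$ be the number of common integer zeros of the
$F_i$ in $P\B$, where $\B$ is a box of positive volume. We say that $\vF$
is a \textit{Hardy-Littlewood system} if for each such $\B$ the singular
series $\mathfrak S$ and the singular integral $\mathfrak J$ converge
absolutely, and
\begin{equation}
\label{asymp}
  \varrho(P)=\mathfrak J\mathfrak SP^{s-rd}+O(P^{s-rd-\delta})
\end{equation}
for some $\delta>0$.

The basic criterion for \eqref{asymp} is due to Birch \cite{B}, and
Schmidt \cite{S} gave a version in terms of $h$-invariants. In the
sharpened form obtained by Dietmann \cite{D} and Schindler \cite{Sch},
Birch's criterion asks that
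\begin{equation}
\label{birch}
  b(\va)>r(r+1)(d-1)2^{d-1}\qquad
  \mbox{for all }\va\in\Z^r\setminus\{\mathbf0\}.
\end{equation}
Rydin Myerson reached a linear dependence on $r$ for quadratic forms whose
real pencil has minimal rank above $8r$ (\cite{RM1}), for non-singular
cubic systems (\cite{RM2}), and for generic systems of any degree
(\cite{RM3}). More recently Kim and Yeon \cite{KY} have treated
non-singular quadratic systems in $4r+1$ variables, and Dietmann and
Wooley \cite{DW} have applied the circle method to semistable cubic
systems in more than $24r^2+12r$ variables.

Each of these hypotheses forces \textit{every} non-zero form in the
rational pencil to have rank at least of order $r$. For diagonal forms
much less is needed. There it is enough that any $j$ independent forms in
the pencil involve, between them, a number of variables proportional to
$j$ (see Davenport and Lewis \cite{DL}). Our main purpose is to obtain a
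criterion of this kind for arbitrary forms. For $1\le j\le r$ define
\[
  b_j=\min_{\dim U=j}\;\max_{\va\in U}\;b(\va),
\]
where $U$ runs over the linear subspaces of $\Q^r$. Then
$b_1\le\ldots\le b_r$, and \eqref{birch} is a condition on $b_1$ alone.
Note that a lower bound for $b_j$ only calls for \textit{one} form of
large rank in each subspace.

\begin{theorem}
\label{main}
Let $F_1,\ldots,F_r\in\Z[X_1,\ldots,X_s]$ be forms of degree $d\ge2$ for
which $b_1>0$ and
\begin{equation}
\label{hyp}
  \sum_{j=1}^r\frac1{b_j}<\frac1{(d-1)2^{d+2}}.
\end{equation}
Then $\vF$ is a Hardy-Littlewood system. If it has a non-singular zero in
each $\Q_p$ and a non-singular real zero in the interior of $\B$, then
$\mathfrak J\mathfrak S>0$.
\end{theorem}

\begin{corollary}
\label{hall}
Each of the conditions
\begin{align}
\label{hall1}
  b_j&>(d-1)2^{d+2}(1+\log r)\,j\qquad(1\le j\le r),\\
\label{hall2}
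  b_j&\ge(d-1)2^{d+3}(1+\log j)^2\,j\qquad(1\le j\le r)
\end{align}
implies that $\vF$ is a Hardy-Littlewood system.
\end{corollary}
\begin{proof}
Comparison with an integral gives $\sum_{j\le r}j^{-1}\le1+\log r$ and
$\sum_{j\le r}j^{-1}(1+\log j)^{-2}<2$, so \eqref{hyp} holds in both
cases.
\end{proof}

The bound in \eqref{hall2} is independent of the number of equations, so
that systems of any size may contain forms of bounded rank. It is also
close to being necessary. We show in section \ref{revisited} that
\begin{equation}
\label{necessary}
  b_j\ge j\qquad(1\le j\le r)
\end{equation}
whenever the variety $F_1=\ldots=F_r=0$ has codimension $r$. For fixed
$d$, therefore, the condition that suffices for \eqref{asymp} differs only
by a logarithmic factor from one that every complete intersection
satisfies.

To give an example, take a graph with $r$ edges and maximal degree
$\Delta$, and attach a block of variables $\vx_u$ to each vertex $u$. To
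each edge $uv$ attach a form $F_{uv}(\vx_u,\vx_v)$ of degree $d$ and rank
at least $K$ that vanishes when either block is zero. A subspace of
dimension $j$ contains a vector $\va$ supported on at least $j$ edges.
From these we can greedily select at least $j/(2\Delta^2)$ edges that
neither meet nor are joined by an edge. Setting the blocks at all other
vertices to zero does not increase the rank of $\va\cdot\vF$, and leaves a
sum of forms in disjoint variables. Hence $b_j\ge Kj/(2\Delta^2)$, and
\eqref{asymp} holds as soon as
\[
  K>(d-1)2^{d+3}\Delta^2(1+\log r).
\]
Here the whole pencil may be spanned by forms of rank $O(\log r)$, while
\eqref{birch} would need them to have rank of order $r^2$.

For quadratic forms a failure of \eqref{hall1} can always be removed by
passing to a subspace. This leads to a statement with no hypothesis on the
forms.

\begin{theorem}
\label{quadratic}
Given any $r$ rational quadratic forms in $s$ variables, there is a
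subspace $W\subset\Q^s$ of codimension at most $16r(1+\log r)$ such that
either all the forms vanish on $W$, or the space spanned by their
restrictions to $W$ has a basis which is a Hardy-Littlewood system.
\end{theorem}

The criterion can also be phrased in Schmidt's terms. The
$h$-\textit{invariant} $h(F)$ of a rational form $F$ is the least number
of products of two rational forms of positive degree with sum $F$. Define
$h_j$ like $b_j$, with $h(\va\cdot\vF)$ in place of $b(\va)$.

\begin{theorem}
\label{cubic}
Integer cubic forms $F_1,\ldots,F_r$ with $h_1>0$ and
$\sum_{j\le r}1/h_j<1/192$ form a Hardy-Littlewood system.
\end{theorem}

Two natural goals are not reached here. We cannot remove the logarithms
from Corollary \ref{hall}. Nor do we improve the theorem of Dietmann and
Wooley \cite{DW} that any $r$ rational cubic forms in more than $30r^2$
variables have a non-trivial rational zero, where one would like a bound
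linear in $r$. Our last result exhibits an obstacle to such a bound.

Call a field $K$ of characteristic zero a \textit{Birch field} if, for
each odd $d$, every diagonal form of degree $d$ over $K$ in sufficiently
many variables has a non-trivial zero. Let $u_K(r)$ be the supremum of
those $s$ for which some system of $r$ cubic forms in $s$ variables over
$K$ has only the trivial zero. Birch's theorem on forms of odd degree
\cite{B0} shows that $u_K(r)$ is finite for Birch fields; for polynomial
bounds in all odd degrees over number fields see \cite{LSZ}.

\begin{theorem}
\label{lower}
There is a Birch field $K$, in which every element is a cube, such that
$u_K(r)/r\to\infty$. There is also a field $K'$ of characteristic zero,
in which every element is a cube, such that
$u_{K'}(r)\gg r\log r/\log\log r$ for large $r$.
\end{theorem}

Thus a linear bound over $\Q$ cannot follow from the solubility of
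diagonal equations in sufficiently many variables alone. The reason is
that a system with few cubic equations can imply an equation of
arbitrarily high degree.

The proof of Theorem \ref{main} starts from the repulsion principle of
Rydin Myerson \cite{RM1}, which goes back to Bentkus and G\"otze \cite{BG}
and M\"uller \cite{M}. We combine it with the idea of \cite{D} and
\cite{Sch} that Weyl's method should produce a rational form of small
rank. The resulting variant of Weyl's inequality says that if the
exponential sum is large at two points whose leading and trailing digits
agree, then their difference is proportional to such a form. A tangent
space argument confines these forms to a variety of small dimension, and
the large values can then be counted one pair of digits at a time.
Dimension bounds are also used scale by scale, in a different way, in
\cite{KY}.

For $d\ge4$, section \ref{higher} gives the analogue of Theorem
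\ref{cubic} and describes the systems that escape Theorem \ref{main}.

\section{Weyl's inequality}
\label{weyl}
Write $|\cdot|$ for the maximum norm and $\|\cdot\|$ for the distance to
the nearest integer, and let
\[
  S(\al)=\sum_{\vx\in P\B\cap\Z^s}e(\al\cdot\vF(\vx))\qquad(\al\in\R^r).
\]
For a tuple $X=(\vx^{(1)},\ldots,\vx^{(d-1)})$ of vectors in $\Z^s$ and
$1\le i\le s$ put
\[
  \Phi_i(\al;X)=\sum_{1\le i_1,\ldots,i_{d-1}\le s}
  \frac{\partial^d(\al\cdot\vF)}
  {\partial X_i\,\partial X_{i_1}\cdots\partial X_{i_{d-1}}}\,
  x^{(1)}_{i_1}\cdots x^{(d-1)}_{i_{d-1}}.
\]
This is linear in $\al$, and is an integer if $\al\in\Z^r$. Fix $c>0$,
depending only on $\vF$, such that
\begin{equation}
\label{small}
  |\Phi_i(\al;X)|\le\tfrac12\quad\mbox{whenever}\quad|X|\le H
  \mbox{ and }|\al|\le cH^{1-d}.
\end{equation}
Let $N(H;Q;\al)$ be the number of $X$ with $|X|\le H$ and
$\|\Phi_i(\al;X)\|<Q$ for all $i$. Throughout, $P$ is sufficiently large
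in terms of $\vF$, $\B$ and $\varepsilon$, and implied constants depend
only on these data.

\begin{lemma}
\label{differencing}
Let $1\le H\le P$, let $\B'$ be a box, and let $g$ be a real polynomial of
degree less than $d$. Then, uniformly in $\al$, $H$, $\B'$ and $g$,
\[
  \Big|P^{-s}\sum_{\vx\in P\B'\cap\Z^s}e(\al\cdot\vF(\vx)+g(\vx))
  \Big|^{2^{d-1}}
  \ll P^\varepsilon H^{-(d-1)s}N(H;H^{d-1}P^{-d};\al).
\]
\end{lemma}
\begin{proof}
This is Weyl differencing followed by Davenport's shrinking lemma, the
terms of lower degree being removed by the differencing. See Lemmas 2.1 to
2.4 of \cite{B}, and \S3 of \cite{RM1}.
\end{proof}

\begin{lemma}
\label{kernel}
Let $\va\in\Z^r$ and $H\ge1$. The number of $X$ with $|X|\le H$ and
$\Phi_i(\va;X)=0$ for all $i$ is $O(H^{(d-1)s-b(\va)})$, uniformly in
$\va$.
\end{lemma}
\begin{proof}
For $\va\ne\mathbf0$ see Lemma 3 of \cite{D}. For $\va=\mathbf0$ we have
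$b(\va)=0$, and the bound is trivial.
\end{proof}

The following is our variant of Weyl's inequality. Its conclusion does not
involve the size of $\va$, which in the application can be a large power
of $P$.

\begin{lemma}
\label{twopoint}
Let $k\ge0$ and $1\le H\le P$. Suppose that $|S(\al)|$ and $|S(\al')|$ are
both at least $P^{s-k}$, and that
\[
  \al-\al'=\lambda\va,\qquad\va\in\Z^r,\qquad
  \lambda\ge H^{d-1}P^{-d},\qquad|\al-\al'|\le cH^{1-d}.
\]
Then $H^{b(\va)}\le P^{2^dk+\varepsilon}$.
\end{lemma}
\begin{proof}
Put $\bet=\al-\al'$. As in \cite{RM1}, we write
\[
  S(\al)\overline{S(\al')}=\sum_{\mathbf z}\;
  \sum_{\vx\in P\B\cap(P\B-\mathbf z)}
  e\big(\al\cdot\vF(\vx)-\al'\cdot\vF(\vx+\mathbf z)\big),
\]
where $\vx$ and $\mathbf z$ are integer vectors. Only $O(P^s)$ values of
$\mathbf z$ contribute, so for one of them the inner sum has modulus
$\gg P^{s-2k}$. Its phase differs from $\bet\cdot\vF(\vx)$ by a polynomial
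of degree less than $d$. Lemma \ref{differencing} therefore gives
\[
  N(H;H^{d-1}P^{-d};\bet)\gg H^{(d-1)s}P^{-2^dk-\varepsilon/2}.
\]
If $X$ is counted on the left, then by \eqref{small}
\[
  \lambda|\Phi_i(\va;X)|=|\Phi_i(\bet;X)|=\|\Phi_i(\bet;X)\|
  <H^{d-1}P^{-d}\le\lambda.
\]
So all the integers $\Phi_i(\va;X)$ vanish, and Lemma \ref{kernel} yields
$H^{b(\va)}\ll P^{2^dk+\varepsilon/2}$. The claim follows since $P$ is
large.
\end{proof}

\section{Birch's theorem with forms of small rank}
\label{revisited}
We begin with the geometry of the pencil. The rank is unchanged by
non-zero scalar factors. It is subadditive, because $V^*_{\va+\va'}$
contains $V^*_\va\cap V^*_{\va'}$, and the intersection of two cones has
codimension at most the sum of their codimensions. Moreover each set
$\{\va\in\C^r:b(\va)\le\sigma\}$ is Zariski closed, by the semicontinuity
of fibre dimension in a projective family. For an integer
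$0\le\sigma\le s$, let $Z_\sigma$ be the Zariski closure in $\C^r$ of
\[
  \{\va\in\Q^r:b(\va)\le\sigma\}.
\]

\begin{lemma}
\label{tangent}
We have $\dim Z_\sigma\le\#\{j:b_j\le2\sigma\}$.
\end{lemma}
\begin{proof}
Let $Z$ be an irreducible component of $Z_\sigma$ of dimension $j\ge1$.
Then $b\le\sigma$ on $Z$, and the rational points are Zariski dense in
$Z$. Hence $Z$ is defined over $\Q$ and has a smooth rational point $\va$.
The tangent space $T$ to $Z$ at $\va$ is a linear space of dimension $j$
defined over $\Q$. Every $\mathbf v\in T$ is a limit
\[
  \mathbf v=\lim_{\tau\to0}\tau^{-1}(\va(\tau)-\va)
\]
with $\va(\tau)\in Z$. By subadditivity the vectors on the right have rank
at most $2\sigma$, and as this condition is closed, so has $\mathbf v$.
Thus $b_1\le\ldots\le b_j\le2\sigma$.
\end{proof}

\begin{lemma}
\label{cover}
There is a constant $C\ge1$, depending only on $\vF$, such that for every
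$\sigma$ and every prime $p$ the following holds with $D=\dim Z_\sigma$.
\begin{itemize}
\item[(i)] The points of $Z_\sigma\cap\Z^r$ lie in at most $Cp^D$ residue
classes modulo $p$.
\item[(ii)] Any translate of $Z_\sigma\cap[-p,p]^r$ meets at most $Cp^D$
of the cubes $\mathbf n+[0,1)^r$ with $\mathbf n\in\Z^r$.
\end{itemize}
\end{lemma}
\begin{proof}
There are finitely many $\sigma$, so we may fix one. By Noether
normalisation there are $D$ integer linear forms and an integer $n\ge1$
such that, on $Z_\sigma$, each coordinate satisfies a monic equation whose
coefficients are polynomials over $\Z[1/n]$ in these forms. This proves
(i) for $p\nmid n$, and the remaining primes are absorbed into $C$. For
(ii) we use Wongkew's theorem \cite{W}: the points of a ball of radius
$R\ge1$ that lie within a fixed distance of a given real algebraic set of
dimension at most $D$ form a set of volume $O(R^D)$.
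\end{proof}

We can now bound the measure of the set on which $S$ is large. Assume that
$b_1>0$, and put
\[
  \gamma=(d-1)2^{d+2}\sum_{j=1}^r\frac1{b_j},
\]
so that \eqref{hyp} reads $\gamma<1$.

\begin{lemma}
\label{large}
Uniformly for $k\ge0$ we have
\begin{equation}
\label{levelset}
  \operatorname{meas}\{\al\in[0,1)^r:|S(\al)|\ge P^{s-k}\}
  \ll P^{-rd+\gamma k+\varepsilon}.
\end{equation}
Consequently
\begin{equation}
\label{moment}
  \int_{[0,1)^r}|P^{-s}S(\al)|^\gamma\,d\al\ll P^{-rd+\varepsilon}.
\end{equation}
\end{lemma}
\begin{proof}
Fix a prime $p\ge1/c$ with $C^d\le p^\varepsilon$, and define the integer
$L$ by $p^L\le P^d<p^{L+1}$. Each $\al\in[0,1)^r$ is uniquely of the form
\[
  \al=\om+p^{-L}\vm,\qquad\om\in[0,p^{-L})^r,\qquad
  \vm\in\Z^r\cap[0,p^L)^r.
\]
Fix $\om$, and let $\mathcal A$ be the set of $\vm$ for which
$|S(\al)|\ge P^{s-k}$. We shall bound $\#\mathcal A$ uniformly in $\om$.

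Call $\vm,\vm'\in\mathcal A$ $l$-\textit{equivalent} if
\[
  \vm\equiv\vm'\pmod{p^l}\quad\mbox{and}\quad
  \lfloor m_ip^{l-L}\rfloor=\lfloor m_i'p^{l-L}\rfloor\quad(1\le i\le r),
\]
that is, if in each coordinate the first $l$ and the last $l$ of the $L$
digits to base $p$ agree. All of $\mathcal A$ lies in one class for $l=0$,
and the classes are single points for $l=l_0:=\lceil L/2\rceil$. Define
$\Lambda$ by
\[
  p^\Lambda=P^{(d-1)(2^dk+\varepsilon)},
\]
and put $\sigma_0=\sigma_1=s$ and
$\sigma_l=\min\{s,\lfloor\Lambda/(l-1)\rfloor\}$ for $l\ge2$. We claim
that if $0\le l<l_0$ and $\vm,\vm'$ are $l$-equivalent, then
\begin{equation}
\label{claim}
  b(\vm-\vm')\le\sigma_l.
\end{equation}
We may assume that $l\ge2$. Write $\vm-\vm'=p^l\va$ with $\va\in\Z^r$, and
let $H^{d-1}=p^{l-1}$. As $2l<L$, we have $H^{d-1}\le P^{d/2}$ and hence
$1\le H\le P$. The points $\al,\al'$ corresponding to $\vm,\vm'$ satisfy
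\[
  \al-\al'=p^{l-L}\va,\qquad p^{l-L}\ge H^{d-1}P^{-d},\qquad
  |\al-\al'|<p^{-l}\le cH^{1-d}.
\]
Lemma \ref{twopoint} now gives $(l-1)b(\va)\le\Lambda$, which proves
\eqref{claim}.

Let $D_l=\dim Z_{\sigma_l}$, and let $\vm$ run through the $l$-equivalence
class of a fixed $\vm'$, where $l<l_0$. By \eqref{claim}, every rational
multiple of $\vm-\vm'$ lies in $Z_{\sigma_l}$. Applying Lemma
\ref{cover}(i) to $p^{-l}(\vm-\vm')$, we see that $\vm$ occupies at most
$Cp^{D_l}$ residue classes modulo $p^{l+1}$. Applying Lemma
\ref{cover}(ii) to $p^{l+1-L}(\vm-\vm')$, which has norm less than $p$, we
see that the vector with entries $\lfloor m_ip^{l+1-L}\rfloor$ takes at
most $Cp^{D_l}$ values. Each $l$-equivalence class therefore splits into
at most $C^2p^{2D_l}$ classes at the next stage.

By Lemma \ref{tangent},
\[
  \sum_{l=0}^{l_0-1}D_l
  \le2r+\sum_{l\ge2}\#\{j:(l-1)b_j\le2\Lambda\}
  \le2r+2\Lambda\sum_{j=1}^r\frac1{b_j}.
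\]
Since $C^L\le p^{\varepsilon L/d}\le P^\varepsilon$, it follows that
\[
  \#\mathcal A\le C^{L+1}p^{4r}P^{\gamma k+2^{-d}\gamma\varepsilon}
  \ll P^{\gamma k+(1+\gamma)\varepsilon}.
\]
The range of $\om$ has measure $p^{-Lr}\ll P^{-rd}$. Integrating over
$\om$ and renaming $\varepsilon$ gives \eqref{levelset}.

For \eqref{moment}, note that $S(\al)\ll P^s$, so that the $\al$ with
$|S(\al)|\ge P^s$ are covered by the case $k=0$. Those with
$|S(\al)|\le P^{s-rd/\gamma}$ contribute at most $P^{-rd}$. The remaining
values of $|S(\al)|$ fall into $O(\log P)$ dyadic ranges, and by
\eqref{levelset} each contributes $O(P^{-rd+\varepsilon})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let
\[
  A(q,\va)=q^{-s}\sum_{\vx\bmod q}e(\va\cdot\vF(\vx)/q),\qquad
  I(\vy)=\int_\B e(\vy\cdot\vF(\vx))\,d\vx,
\]
so that $\mathfrak S=\sum_q\sum_\va A(q,\va)$ and
$\mathfrak J=\int_{\R^r}I(\vy)\,d\vy$. Here and below $\va$ runs modulo
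$q$ with $(a_1,\ldots,a_r,q)=1$. Let $\mathfrak M(Q)\subset\R^r/\Z^r$
consist of the points $\va/q+P^{-d}\vy$ with $q\le Q$ and $|\vy|\le Q$. We
take $Q=P^{1/(2r+4)}$. The arcs of $\mathfrak M(2Q)$ are then disjoint,
and their total measure is $O(Q^{2r+1}P^{-rd})$. On them, splitting the
sum into residue classes modulo $q$ and comparing with an integral gives
\begin{equation}
\label{major}
  S(\va/q+P^{-d}\vy)=P^sA(q,\va)I(\vy)+O(P^{s-1}Q^2)
\end{equation}
(see \S5 of \cite{B}). The integral of the error term over
$\mathfrak M(2Q)$ is $O(P^{s-rd}Q^{-1})$.

Lemma 4 of \cite{D} states that, for $0<\theta\le1$, either
$S(\al)\ll P^{s-2^{1-d}b_1\theta+\varepsilon}$, or there are
$1\le q\ll P^{r(d-1)\theta}$ and $\va\in\Z^r$ with
$|q\al-\va|\ll P^{-d+r(d-1)\theta}$. Choose $\theta$ so that
$P^{r(d-1)\theta}=Q^{1/2}$. As $b_1>0$, we obtain $S(\al)\ll P^{s-\eta}$
outside $\mathfrak M(Q)$, for some fixed $\eta>0$. Since $\gamma<1$, this
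and \eqref{moment} give
\begin{equation}
\label{minor}
  \int_{\al\notin\mathfrak M(Q)}|S(\al)|\,d\al
  \ll P^{s-rd-(1-\gamma)\eta+\varepsilon}\ll P^{s-rd}Q^{-\kappa}
\end{equation}
for some fixed $0<\kappa\le1$.

Now apply \eqref{major} and \eqref{minor} on
$\mathfrak M(2Q)\setminus\mathfrak M(Q)$. We find that
\begin{equation}
\label{tail}
  \sum_{q}\sum_{\va}\int_{Q<\max\{q,|\vy|\}\le2Q}
  |A(q,\va)I(\vy)|\,d\vy\ll Q^{-\kappa}.
\end{equation}
This no longer involves $P$, so it holds for every large $Q$. Summing over
dyadic ranges shows that $\sum_q\sum_\va\int|A(q,\va)I(\vy)|\,d\vy$ is
finite. Because $A(1,\mathbf0)=1$, and $I$ is continuous with
$I(\mathbf0)>0$, both $\mathfrak S$ and $\mathfrak J$ converge absolutely.
By \eqref{major} and \eqref{tail},
\[
  \int_{\mathfrak M(Q)}S(\al)\,d\al
  =P^{s-rd}\big(\mathfrak J\mathfrak S+O(Q^{-\kappa})\big),
\]
and together with \eqref{minor} this proves \eqref{asymp}.

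Positivity follows in the usual way. The series $\mathfrak S$ is an
absolutely convergent product of $p$-adic densities, each of which is
positive by Hensel's lemma. As $I$ is integrable, the image under $\vF$ of
Lebesgue measure on $\B$ has a continuous density, whose value at the
origin is $\mathfrak J$. If $\vF$ is a submersion at an interior zero,
this density is bounded away from zero near the origin.
\end{proof}

The converse statement \eqref{necessary} rests on the next lemma.

\begin{lemma}
\label{bertini}
Every subspace $U\subset\Q^r$ contains a vector $\va$ such that all the
forms $\mathbf u\cdot\vF$ with $\mathbf u\in U$ vanish on $V_\va^*$.
\end{lemma}
\begin{proof}
We may assume that these forms are not all zero. By Euler's identity,
$V_\va^*$ is the cone over the singular locus of the hypersurface
$\va\cdot\vF=0$. By Bertini's theorem, this locus lies in the base locus
of the linear system for all $\va$ in a non-empty Zariski open subset of
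$U\otimes\C$. Such a subset contains a point of $U$.
\end{proof}

Choose $U$ of dimension $j$ attaining the minimum in the definition of
$b_j$. By Lemma \ref{bertini}, the corresponding forms vanish on a cone of
codimension at most $b_j$. Imposing $r-j$ further equations, we see that
$F_1=\ldots=F_r=0$ has codimension at most $b_j+r-j$. This proves
\eqref{necessary}.

\section{Systems of quadratic forms}
For $d=2$ and $\va\in\Q^r$, the variety $V_\va^*$ is a linear space
defined over $\Q$. We can therefore restrict the system to it.

\begin{proof}[Proof of Theorem \ref{quadratic}]
Put $M=16(1+\log r)$. For a subspace $W\subset\Q^s$ let $r(W)$ be the
dimension of the space spanned by the restrictions of the forms to $W$.
Choose $W$ to minimise
\begin{equation}
\label{potential}
  \operatorname{codim}W+Mr(W),
\end{equation}
and among such $W$ to minimise $r(W)$. Comparison with $\Q^s$ shows that
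$\operatorname{codim}W\le Mr$.

Suppose that $r(W)>0$. Choose coordinates on $W$ and a basis of the
restricted forms with integer coefficients, and let the $b_j$ refer to
this system. If $b_j\le Mj$ for some $j$, then Lemma \ref{bertini}
provides a subspace $W'$ of codimension at most $Mj$ in $W$ with
$r(W')\le r(W)-j$. Passing to $W'$ does not increase \eqref{potential} and
decreases $r(W)$, contrary to our choice. Hence $b_j>Mj$ for all $j$. As
$r(W)\le r$, condition \eqref{hall1} holds.
\end{proof}

\section{Systems of cubic forms}
\begin{proof}[Proof of Theorem \ref{cubic}]
For a cubic form, the $h$-invariant over $\overline\Q$ is at most the
codimension of the singular locus (\cite{DW}, Lemma 2.2). The
$h$-invariant over $\Q$ is at most three times that over $\overline\Q$
(\cite{KP}, Theorem A). Hence $h_j\le3b_j$, and so $\sum1/b_j<1/64$, which
is \eqref{hyp} for $d=3$.
\end{proof}

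The argument of the previous section breaks down for $d=3$, since the
quadratic forms defining $V_\va^*$ may have no non-trivial real zero in
common. Theorem \ref{lower} exploits definite quadratic forms as well. Its
proof uses the Koszul complex to factor an equation of high degree into
linear steps, an idea suggested by the linear matrix factorisations of
\cite{HUB}.

\begin{lemma}
\label{koszul}
Let $K$ be a field with a valuation $v$, value group $\Gamma$ and formally
real residue field. Let $n,w\ge2$ be integers, put $m=w^n$ and
$k=w^{n-1}$, and suppose that $\Gamma/(2n+1)\Gamma$ has at least $m$
elements. Then there is a system of $r$ cubic forms over $K$ in
\[
  s=m\binom mk^{n-1}
\]
variables that has only the trivial zero, with $r\le2ns/w$.
\end{lemma}
\begin{proof}
Choose $a_1,\ldots,a_m\in K^*$ whose valuations are distinct modulo
$(2n+1)\Gamma$. Let $E=K^m$, with basis $e_1,\ldots,e_m$. Our variables
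are the coordinates of $m$ vectors
\[
  \vx_1,\ldots,\vx_m\in\big(\textstyle\bigwedge^kE\big)^{\otimes(n-1)},
\]
and $Q_j$ denotes the sum of the squares of the coordinates of $\vx_j$.

Let $\partial$ be the contraction on $\bigwedge E$ with
$\partial e_j=Q_j$. For $1\le i<n$, let $\partial_i$ denote $\partial$
acting on the $i$-th tensor factor, and let $\mu_{ij}$ denote left
exterior multiplication by $e_j$ on that factor. Operators on different
factors commute, and
\begin{equation}
\label{homotopy}
  \partial_i\mu_{ij}=Q_j-\mu_{ij}\partial_i.
\end{equation}
Consider the equations
\begin{align}
\label{first}
  \partial_i\vx_j&=0\qquad(1\le i<n,\;1\le j\le m),\\
\label{second}
  \sum_{j=1}^ma_jQ_j\,\mu_{1j}\cdots\mu_{n-1,j}\,\vx_j&=0.
\end{align}
Each coordinate of the left hand sides is a cubic form. The ratio of the
number of these forms to $s$ is
\[
  (n-1)\frac{k}{m-k+1}+\frac1m\Big(\frac{m-k}{k+1}\Big)^{n-1}
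  \le\frac{n-1}{w-1}+\frac1w\le\frac{2n}{w}.
\]

Given a solution over $K$, apply $\partial_1\cdots\partial_{n-1}$ to
\eqref{second}. By \eqref{homotopy} and \eqref{first} we obtain
\begin{equation}
\label{hidden}
  \sum_{j=1}^ma_jQ_j^n\vx_j=0.
\end{equation}
Write $v(\vx)$ for the least valuation of a coordinate of $\vx$. If
$\vx_j\ne0$, then $v(Q_j)=2v(\vx_j)$, as the residue field is formally
real. The $j$-th term of \eqref{hidden} then has valuation
$v(a_j)+(2n+1)v(\vx_j)$. These values are distinct for distinct $j$, so
\eqref{hidden} forces every $\vx_j$ to vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $\Z_{(\ell)}$ be the group of rationals with denominator prime to
$\ell$, and put
\[
  \Gamma=\bigoplus_{\ell\ge5\text{ prime}}\Z_{(\ell)}^{\ell},\qquad
  \Gamma'=\bigoplus_{i=1}^\infty\Z_{(5)}.
\]
Order these groups by embedding them in $\R$, and let $K$ and $K'$ be the
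fields of Hahn series with real coefficients and exponents in $\Gamma$ and
$\Gamma'$. Both are henselian with residue field $\R$, so for odd $d$
every unit is a $d$-th power. Hence $K^*/K^{*d}\cong\Gamma/d\Gamma$, and
similarly for $K'$. As $\Gamma$ and $\Gamma'$ are $3$-divisible, every
element of either field is a cube.

The group $\Gamma/d\Gamma$ is finite. So in a diagonal form of odd degree
$d$ over $K$ in sufficiently many variables, either some coefficient
vanishes or the ratio of two coefficients is a $d$-th power. In both cases
there is a non-trivial zero. Thus $K$ is a Birch field.

Let $\ell=2n+1\ge5$ be prime. Then $\Gamma/\ell\Gamma$ has
$\ell^\ell\ge n^{2n}$ elements, and Lemma \ref{koszul} with $w=n^2$ gives
an $r$ with $u_K(r)\ge nr/2$. Combining systems in disjoint variables
shows that $u_K(r+r')\ge u_K(r)+u_K(r')$. Hence $u_K(r)/r$ tends to its
supremum, which is infinite.

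Over $K'$ we may take $n=2$ and any $w\ge4$. This gives $r_w$ forms in
$s_w\le w^{2w+2}$ variables, where $r_w\le4s_w/w\le s_w$. For large $r$,
choose $w$ maximal with $w^{2w+2}\le r$. Then
\[
  u_{K'}(r)\ge\lfloor r/r_w\rfloor s_w\ge\frac{rw}{8}
  \gg\frac{r\log r}{\log\log r}.\qedhere
\]
\end{proof}

\section{Systems of higher degree forms}
\label{higher}
Baily and Lampert \cite{BL} have shown that there is a constant $A(d)$
such that $h(\va\cdot\vF)\le A(d)b(\va)$ for rational forms of degree $d$.
Thus $h_j\le A(d)b_j$, and by Theorem \ref{main} a system with $h_1>0$ and
\[
  \sum_{j=1}^r\frac1{h_j}<\frac1{A(d)(d-1)2^{d+2}}
\]
is a Hardy-Littlewood system. In particular, a condition of the form
$h_j\gg_d j(1+\log j)^2$ suffices for any number of equations.

Finally, Corollary \ref{hall} and Lemma \ref{bertini} combine to an
inverse theorem valid in every degree. If integer forms $F_1,\ldots,F_r$
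of degree $d$ do not form a Hardy-Littlewood system, then for some $j\ge1$
there is a $j$-dimensional subspace $U\subset\Q^r$ such that all the forms
$\mathbf u\cdot\vF$ with $\mathbf u\in U$ vanish on one cone, which is
defined by rational forms of degree $d-1$ and has codimension less than
$(d-1)2^{d+3}j(1+\log j)^2$.

\end{document}
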